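\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[textwidth=420pt,textheight=600pt]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\thepart}{\Roman{part}}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\pO}{\partial\Omega}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Dahlberg's theorem and its converse in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

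\begin{abstract}
We characterize the uniform domains with Ahlfors regular boundary in the Heisenberg group $\HH^n$ whose harmonic measure, for the sub-Laplacian, is an $A_\infty$ weight with respect to surface measure. For every $n\ge1$ this happens exactly when the boundary satisfies the strong geometric lemma with vertical planes. For $n\ge2$ it happens exactly when the domain is chord-arc. Consequently, Dahlberg's theorem holds above every intrinsic Lipschitz graph in $\HH^n$ if $n\ge2$, and it fails in $\HH^1$.

Part \ref{part:I} treats the free boundary direction, by a compactness argument and, in $\HH^1$, by a divergence identity applied on sawtooth regions. Part \ref{part:II} proves absolute continuity, by an integration by parts against a regularized distance which requires no change of variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Previous Results}

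In 1977 Dahlberg \cite{Da} proved that the harmonic measure of a Euclidean Lipschitz domain is an $A_\infty$ weight with respect to surface measure. It took another forty years to isolate the geometry responsible for this. For quantitatively connected domains the answer is the following.

\begin{theorem}\label{thm:euclid}
For a uniform domain $\Omega\subset\RR^d$, $d\ge3$, with Ahlfors regular boundary, the following are equivalent: harmonic measure is in $A_\infty(\sigma)$; $\pO$ is uniformly rectifiable; $\Omega$ is a chord-arc domain.
\end{theorem}

Absolute continuity in chord-arc domains is due to David and Jerison \cite{DJ} and to Semmes \cite{Se}. The other two implications are in \cite{HMU} and \cite{AHMNT}. Hofmann, Martell, Mayboroda, Toro and Zhao \cite{HMMTZ} extended Theorem \ref{thm:euclid} to Dahlberg--Kenig--Pipher operators, for which the integration by parts of \cite{HMU} breaks down. They replaced it by a compactness argument and an extrapolation from sawtooth subdomains. For the Laplacian, connectivity was analyzed in full in \cite{AHMMT}. There is also a parabolic theory \cite{LM,BHMN,BHHW}, in which the naive analogue of Dahlberg's theorem is false \cite{KW}.

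Much less is known for the sub-Laplacian on $\HH^n$. The boundary behavior of positive solutions in NTA domains was worked out by Capogna and Garofalo \cite{CG}. Quantitative absolute continuity was proved by Capogna, Garofalo and Nhieu \cite{CGN} for smooth domains with an outer ball condition. Orponen and Villa \cite{OV} solved the $L^2$ Dirichlet problem in flag domains of $\HH^1$, which are Lipschitz domains invariant under vertical translations. The natural counterparts of Lipschitz domains, however, are the regions above \emph{intrinsic Lipschitz graphs} \cite{FS}, which can be fractal in the Euclidean sense. To our knowledge, both Dahlberg's theorem for these regions and the free boundary half of Theorem \ref{thm:euclid} have remained open in every $\HH^n$. Commutators obstruct both directions: they add a solid term to the Rellich identity, and $|\nabla u|^2$ need not be subharmonic when $u$ is harmonic.

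The geometric side is better understood. F\"assler, Orponen and Rigot \cite{FOR}, building on work of Naor and Young \cite{NY}, showed that boundaries of chord-arc domains have big pieces of intrinsic Lipschitz graphs. Chousionis, Li and Young proved that such graphs satisfy the strong geometric lemma when $n\ge2$ \cite{CLY1}, and that this fails when $n=1$ \cite{CLY2}.

\subsection{Main Result and Proof Techniques}

The terms below are defined in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\HH^n$, $n\ge1$, be a uniform domain with Ahlfors regular boundary. The following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The harmonic measure of the sub-Laplacian is in $A_\infty(\sigma)$.
\item $\pO$ satisfies the strong geometric lemma.
\item Bounded harmonic functions in $\Omega$ satisfy the Carleson measure estimate.
\end{enumerate}
They imply each of the following:
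\begin{enumerate}[label=\textup{(\arabic*)},start=4]
\item $\Omega$ is a chord-arc domain.
\item $\pO$ has big pieces of intrinsic Lipschitz graphs.
\end{enumerate}
If $n\ge2$, all five conditions are equivalent.
\end{theorem}

\begin{corollary}\label{cor:main}
If $n\ge2$, the harmonic measure of the region above any intrinsic $\kappa$-Lipschitz graph in $\HH^n$ is in $A_\infty(\sigma)$, with constants depending only on $n$ and $\kappa$. In $\HH^1$ there is an intrinsic Lipschitz graph for which it is not in $A_\infty(\sigma)$.
\end{corollary}

\begin{remark}
We do not treat domains that fail to be uniform. In $\HH^1$ we disprove the $A_\infty$ property, but we do not claim that harmonic measure is singular.
\end{remark}

By \emph{allowable constants} we mean $n$, the constants of uniformity and Ahlfors regularity, and the constants in whichever of (1)--(5) is being assumed. Implicit constants depend only on these, so all the implications are quantitative.

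Part \ref{part:I} rests on the key idea of \cite{HMMTZ}: exterior corkscrews survive small perturbations, so it suffices to find them in a blow-up limit. In \cite{HMMTZ} the small quantity is the oscillation of the coefficients, and the limit is handled by Theorem \ref{thm:euclid}. Here there is no such theorem to fall back on. We instead make the oscillation of the logarithm of the Poisson kernel small, and rule out the limit by a touching argument of Caffarelli's type \cite{CS}. Compactness was applied to Euclidean Green functions in a related way in \cite{DM}. For $n\ge2$, the strong geometric lemma then follows from \cite{FOR,CLY1}. For $n=1$ we find a substitute (Lemma \ref{lem:identity}) for the integration by parts of \cite{HMU}, apply it on sawtooth regions, and bootstrap to a Carleson estimate.

Part \ref{part:II} follows the general scheme of Kenig and Pipher \cite{KP}. In place of a flattening map we use identity \eqref{eq:LD}, in which the commutator term is itself a divergence up to a quadratic error. The passage from Carleson measure estimates to $A_\infty$ adapts ideas of \cite{KKPT} and \cite{GMT}.

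\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions}

Points of $\HH^n=\RR^{2n}\times\RR$ are written $p=(\xi,t)$, and we identify $v\in\RR^{2n}$ with $(v,0)$. The group law is
\[
(\xi,t)*(\xi',t')=\Big(\xi+\xi',\ t+t'+\tfrac12\sum_{j=1}^n(\xi_j\xi'_{n+j}-\xi_{n+j}\xi'_j)\Big).
\]
Let $X_j=\partial_{\xi_j}-\frac12\xi_{n+j}\partial_t$, $Y_j=\partial_{\xi_{n+j}}+\frac12\xi_j\partial_t$ and $T=\partial_t=[X_j,Y_j]$. We write $\nabla=(X_1,\dots,X_n,Y_1,\dots,Y_n)$, $\divg$ for the horizontal divergence, and $\nabla^2$ for the full matrix of second horizontal derivatives. \emph{Harmonic} means annihilated by $\LL=\divg\nabla$. Put $\nabla^\perp=(Y_1,\dots,Y_n,-X_1,\dots,-X_n)$. Since $[\LL,X_j]=-2Y_jT$ and $[\LL,Y_j]=2X_jT$, smooth functions satisfy
\begin{gather}
\tfrac12\LL|\nabla f|^2=|\nabla^2f|^2+\nabla f\cdot\nabla\LL f+2\,\nabla^\perp f\cdot\nabla Tf,\label{eq:bochner}\\
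\nabla^\perp f\cdot\nabla f=0,\qquad \divg\nabla^\perp f=n\,Tf.\label{eq:perp}
\end{gather}

Let $d$ be the Carnot--Carath\'eodory distance, so that $d(0,(\xi,t))\approx|\xi|+|t|^{1/2}$. Set $m=2n+1$. Balls $B(p,r)$ have volume $cr^{m+1}$. All our notions are invariant under left translations, unitary rotations of $\xi$, and the dilations $\dil_r(\xi,t)=(r\xi,r^2t)$.

A function $\lambda(p)=a\cdot\xi+c$ is called \emph{affine}, and \emph{unit affine} if $|a|=1$. Affine functions are harmonic. The zero set $P$ of a unit affine function is a \emph{vertical plane}. One has $d(p,P)=|\lambda(p)|$, and this distance is attained along the line $s\mapsto p*sa$.

Throughout, either $\Omega$ is bounded or $\pO$ is unbounded. We write $R_0=\diam\pO$, $\delta=d(\cdot,\pO)$, $\sigma=\mathcal H^m|_{\pO}$, and $\Delta(x,r)=B(x,r)\cap\pO$ for $x\in\pO$.

\begin{defn}
The boundary is \textbf{Ahlfors regular} if $\sigma(\Delta(x,r))\approx r^m$ for $r<R_0$. The domain is \textbf{uniform} if there is $M\ge1$ such that any $p,p'\in\Omega$ are joined by a horizontal curve of length at most $Md(p,p')$, at each point of which $M\delta$ is at least the length of the shorter of the two subarcs. It is \textbf{chord-arc} if it is uniform, has Ahlfors regular boundary, and satisfies the \textbf{exterior corkscrew condition}: $B(x,r)\setminus\overline\Omega$ contains a ball of radius $cr$ whenever $x\in\pO$ and $r<R_0$.
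\end{defn}

Along these curves
\begin{equation}\label{eq:curve}
\delta\ge\min\{\delta(p),\delta(p')\}/(2M).
\end{equation}
Uniformity also provides interior corkscrew points $A(x,r)$, with $B(A(x,r),cr)\subset\Omega\cap B(x,r)$ for $r<R_0$.

\begin{defn}
For a closed set $E$ and $x\in E$ let
\[
\beta_E(x,r)^2=\min_P\ r^{-m}\int_{E\cap B(x,r)}\Big(\frac{d(y,P)}r\Big)^2d\mathcal H^m(y),
\]
where $P$ ranges over vertical planes. We say that $E$ satisfies the \textbf{strong geometric lemma} if
\begin{equation}\label{eq:SGL}
\int_0^R\int_{E\cap B(x,R)}\beta_E(y,r)^2\,d\mathcal H^m(y)\,\frac{dr}r\le CR^m\qquad(x\in E,\ R>0).
\end{equation}
\end{defn}

We abbreviate $\beta=\beta_{\pO}$. Since $\beta(x,r)^2\lesssim\min\{1,(R_0/r)^{m+2}\}$, it suffices to check \eqref{eq:SGL} for $R\le cR_0$. If $P$ is a minimizing plane and $r<R_0$, Ahlfors regularity gives
\begin{equation}\label{eq:sup}
d(y,P)\lesssim\beta(x,r)^{2/(m+2)}\,r\qquad\text{for all }y\in\Delta(x,r/2).
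\end{equation}

\begin{defn}
Let $0<\kappa<1$. After a rotation, an \textbf{intrinsic $\kappa$-Lipschitz graph} is a set $\Gamma$ that meets every line $s\mapsto p*se_1$ and satisfies
\begin{equation}\label{eq:cone}
|\xi_1(p)-\xi_1(q)|\le\kappa\,d(p,q)\qquad(p,q\in\Gamma).
\end{equation}
The region above it is $\{p*se_1:p\in\Gamma,\ s>0\}$. We say that $\pO$ has \textbf{big pieces of intrinsic Lipschitz graphs} if, for fixed $\kappa$ and $c>0$, every $\Delta(x,r)$ with $r<R_0$ meets such a graph in a set of measure at least $cr^m$.
\end{defn}

These graphs are Ahlfors regular, and every set satisfying \eqref{eq:cone} is contained in one \cite{FS,NY}.

\begin{defn}
Let $\omega^p$ be the harmonic measure of $\LL$ in $\Omega$. We write $\omega\in A_\infty(\sigma)$ if there are $K,C,\theta>0$ such that
\[
\frac{\omega^p(E)}{\omega^p(\Delta(x,r))}\le C\Big(\frac{\sigma(E)}{\sigma(\Delta(x,r))}\Big)^\theta
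\]
for all Borel sets $E\subset\Delta(x,r)$ and all $p\in\Omega\setminus B(x,Kr)$. The \textbf{Carleson measure estimate} is the bound
\begin{equation}\label{eq:CME}
\int_{B(x,r)\cap\Omega}|\nabla u|^2\,\delta\le Cr^m\|u\|_\infty^2\qquad(x\in\pO,\ r<R_0)
\end{equation}
for all bounded harmonic functions $u$ in $\Omega$.
\end{defn}

\subsection{Properties of solutions and harmonic measure}

From now on $\Omega$ is uniform with Ahlfors regular boundary. We use freely the Harnack inequality, the strong maximum principle and the interior derivative estimates for $\LL$ \cite{BLU}, and the Poincar\'e inequality on balls \cite{Je}. The function $\|p\|^{1-m}$, where $\|p\|=(|\xi|^4+16t^2)^{1/4}$, is a multiple of the fundamental solution. Hence the Green function satisfies $G(p,q)\lesssim d(p,q)^{1-m}$.

The potential of $\sigma|_{\Delta(x,r)}$ is $O(r)$, so $\Delta(x,r)$ has capacity $\gtrsim r^{m-1}$. Thus $\Omega$ satisfies the capacity density condition, and the theory of Jerison and Kenig \cite{JK} applies.

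\begin{lemma}\label{lem:JK}
There is $K_0$ such that, for $r<R_0$, $p\in\Omega\setminus B(x,K_0r)$ and Borel $E\subset\Delta(x,r)$,
\[
\omega^p(\Delta(x,2r))\approx\omega^p(\Delta(x,r))\approx r^{m-1}G(p,A(x,r)),\qquad
\frac{\omega^p(E)}{\omega^p(\Delta(x,r))}\approx\omega^{A(x,r)}(E).
\]
\end{lemma}

For NTA domains see \cite{CG}. For uniform domains with the capacity density condition, the first two estimates are proved in \cite{KM}, in a class of Dirichlet spaces that includes $\HH^n$. The change of pole formula follows from them and the boundary Harnack principle \cite{LS}, as in \cite{JK}.

\subsection{Dyadic cubes and Carleson sums}

Fix dyadic cubes on $\pO$ \cite{Ch,HK}, with $\ell(Q)\in2^{\mathbb Z}$, $\ell(Q)<R_0$ and
\[
\Delta(x_Q,c_1\ell(Q))\subset Q\subset\Delta(x_Q,C_1\ell(Q)),\qquad c_1\le1\le C_1.
\]
Put $A_Q=A(x_Q,\ell(Q))$ and $\beta(Q)=\beta(x_Q,2C_1\ell(Q))$. Then \eqref{eq:SGL} for $\pO$ is equivalent to the bound $\sum_{Q\subset Q_0}\beta(Q)^2\sigma(Q)\lesssim\sigma(Q_0)$ for all $Q_0$.

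A pole $p$ is \emph{far} from $Q$ if $d(p,Q)\ge K\ell(Q)$, where $K$ is a sufficiently large allowable constant. In that case Lemma \ref{lem:JK} gives
\begin{equation}\label{eq:CFMS}
G(p,A_Q)/\ell(Q)\approx\omega^p(Q)/\sigma(Q).
\end{equation}
Both $\omega^p$ and $\sigma$ are doubling on the subcubes of $Q$, so the classical theory of weights \cite{CF} applies there. In particular $A_\infty$ is a symmetric relation. It holds as soon as there is $\eta>0$ such that, for all cubes $Q$ and all poles far from them,
\begin{equation}\label{eq:crit}
E\subset Q,\quad\omega^p(E)\le\eta\,\omega^p(Q)\quad\Longrightarrow\quad\sigma(E)\le\sigma(Q)/2.
\end{equation}
If it holds, then $f=\log(d\omega^p/d\sigma)$ and its $\sigma$-averages $f_Q$ satisfy
\begin{equation}\label{eq:log}
e^{f_Q}\approx\omega^p(Q)/\sigma(Q),\qquad\int_Q|f-f_Q|^2d\sigma\lesssim\sigma(Q).
\end{equation}

We also need the John--Nirenberg lemma for Carleson sums, from \cite[Part IV]{DS}.

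\begin{lemma}\label{lem:JN}
Let $\alpha_Q\ge0$. Suppose that every $Q\subset Q_0$ has a subset of measure at least $\theta\sigma(Q)$ on which $\sum_{Q'\subset Q}\alpha_{Q'}1_{Q'}\le N$. Then $\sum_{Q\subset Q_0}\alpha_Q\sigma(Q)\le N\theta^{-1}\sigma(Q_0)$.
\end{lemma}

\begin{proof}
We may assume that finitely many $\alpha_Q$ are nonzero. Let $S$ be the best Carleson constant over the subcubes of $Q_0$. Inside $Q$, stop at the maximal cubes where the sum over ancestors in $Q$, the cube itself included, exceeds $N$. These have total measure at most $(1-\theta)\sigma(Q)$, so $S\le N+(1-\theta)S$.
\end{proof}

\part{From harmonic measure to geometry}\label{part:I}

Section \ref{sec:compact} produces exterior corkscrews for all $n$. We then obtain the strong geometric lemma, in Section \ref{sec:big} for $n\ge2$ and in Section \ref{sec:H1} for $n=1$.

\section{Compactness argument}\label{sec:compact}

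\begin{prop}\label{prop:ext}
If $\omega\in A_\infty(\sigma)$, or if $\pO$ satisfies the strong geometric lemma, then $\Omega$ satisfies the exterior corkscrew condition.
\end{prop}

For a Euclidean counterpart of the second assertion, under a weaker flatness hypothesis, see \cite{Pa}.

\subsection{Selection of a good ball}

\begin{lemma}\label{lem:select}
Assume one of the hypotheses of Proposition \ref{prop:ext}, and let $N\ge1$. There is $c_N>0$ such that every $B(x,r)$, with $x\in\pO$ and $r<R_0$, contains a ball $B(y,N\rho)$ with $y\in\pO$, $\rho\ge c_Nr$, and one of the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Some harmonic function $u$ in $\Omega\cap B(y,N\rho)$ satisfies $C^{-1}\delta\le u\le C\delta$ wherever $\delta\ge\rho/N$. Here $C$ does not depend on $N$.
\item $\Delta(y,N\rho)$ lies within distance $\rho/N$ of a vertical plane.
\end{enumerate}
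\end{lemma}

\begin{proof}
Assume \eqref{eq:SGL}. For each $\varepsilon>0$ there are $y\in\Delta(x,r/2)$ and $s\in[c(\varepsilon)r,r/2]$ with $\beta(y,s)\le\varepsilon$. If $N\rho=s/2$ and $\varepsilon$ is small, then \eqref{eq:sup} gives (ii).

Assume now that $\omega\in A_\infty(\sigma)$. Let $p=A(x,r)$, and take a cube $Q_0\ni x$ with $\ell(Q_0)\approx r$, so small that $p$ is far from it. Let $f$ be as in \eqref{eq:log}, and let $f_k$ be its conditional expectation $k$ generations below $Q_0$. Choose $L$ with $2^{-L}\le c_1/(2N^2)$. For every $J$, orthogonality gives
\[
\sum_{j<J}\int_{Q_0}|f_{(j+1)L}-f_{jL}|^2\,d\sigma\lesssim\sigma(Q_0).
\]
So for some $j<J$, some cube $Q$ of generation $jL$ has $\int_Q|f_{(j+1)L}-f_Q|^2d\sigma\lesssim\sigma(Q)/J$. If $J=J(L)$ is large, then $|f_{Q'}-f_Q|\le1$ for all $Q'\subset Q$ with $\ell(Q')\ge2^{-L}\ell(Q)$.

Set $y=x_Q$ and $N\rho=c_1\ell(Q)/2$. Let $q\in\Omega\cap B(y,N\rho)$ with $\delta(q)\ge\rho/N$. A boundary point nearest to $q$ lies in one of these cubes $Q'$, with $\ell(Q')\approx\delta(q)$. By Harnack's inequality, \eqref{eq:CFMS} and \eqref{eq:log}, we have $G(p,q)/\delta(q)\approx e^{f_Q}$. Hence (i) holds with $u=e^{-f_Q}G(p,\cdot)$.
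\end{proof}

\subsection{Limiting sets}

Call a nonempty closed set $E\subset\HH^n$ \emph{permeable} if it has the following two properties.
\begin{itemize}
\item It is the support of a measure $\mu$ with $\mu(B(x,r))\approx r^m$ for all $x\in E$ and $r>0$.
\item Any $p,p'\notin E$ are joined by a curve of length at most $Md(p,p')$ on which $d(\cdot,E)\ge\min\{d(p,E),d(p',E)\}/(2M)$.
\end{itemize}
We write $E_j\to E$ if $d(\cdot,E_j)\to d(\cdot,E)$ locally uniformly. Any sequence of closed sets containing $0$ has a convergent subsequence. Both properties pass to such limits, by weak compactness of the measures and the Arzel\`a--Ascoli theorem for the curves. In particular, every \emph{blow-up} $\lim\dil_{1/r_j}(x^{-1}*E)$ of a permeable set, with $x\in E$ and $r_j\to0$, is permeable.

\begin{lemma}\label{lem:limit}
Let $E$ be permeable. Then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $E$ contains no vertical plane;
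\item $E$ is not contained in a vertical plane;
\item no harmonic function $u$ in $\HH^n\setminus E$ satisfies $u\approx d(\cdot,E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $E$ has empty interior and connected complement, which gives (a).

Suppose that $E\subset P$. Lebesgue measure on $P$ is Ahlfors regular of dimension $m$, so it dominates a multiple of $\mu$, and $E$ has a point of density in $P$. A blow-up at that point is a vertical plane, contrary to (a). This proves (b).

Suppose that $u$ is as in (c). Extended by zero, $u$ is Lipschitz. Along any blow-up, a subsequence of $u(x*\dil_{r_j}\cdot)/r_j$ converges locally uniformly to a function with the same properties. So we may replace $(E,u)$ by its blow-ups.

\smallskip\noindent\textbf{Step 1.} \emph{We may assume that $0\in E$ and that $E$ misses $H=\{\xi_1>0\}$.}

Take $q\notin E$, a nearest point $x\in E$, and a unit speed geodesic $\gamma$ from $x$ to $q$. Then $d(\gamma(s),E)=s$. Geodesics of $\HH^n$ are smooth, so after a blow-up at $x$ and a rotation we have $d(se_1,E)=s$ for all $s>0$. Lifting the two equal sides of an isosceles triangle with base $w$ and symplectic area $\tau$ shows that
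\[
d(0,(w,\tau))\le|w|+8\tau^2/|w|^3.
\]
For fixed $p$, the point $(se_1)^{-1}*p=(w,\tau)$ has $|w|=s-\xi_1(p)+O(1/s)$ and $\tau=O(s)$. So every $p\in H$ lies in $B(se_1,s)$ for large $s$, and hence $p\notin E$.

\smallskip\noindent\textbf{Step 2.} \emph{A further blow-up of $u$ is linear in $H$.}

Let $\alpha(r)=\inf_{H\cap B(0,r)}u/\xi_1$. Since $u(se_1)\lesssim s$, this quantity increases to a finite limit $\alpha$ as $r\downarrow0$. Let $u_j=u(\dil_{r_j}\cdot)/r_j\to u_0$ be a blow-up at $0$, with limiting set $E_0$. Then $u_0\ge\alpha\xi_1$ in $H$.

If equality fails somewhere, the strong maximum principle gives $u_0(e_1)\ge\alpha+2\eta$ for some $\eta>0$. Fix a large dimensional constant $L$. For large $j$, the function $w_j=u_j-\alpha(Lr_j)\xi_1$ is nonnegative and harmonic in $H\cap B(0,L)$, and $w_j(e_1)\ge\eta$.

Let $y\in\partial H\cap B(0,1)$ and $n_y(q)=\|(y*e_1)^{-1}*q\|$. Then $\{n_y<1\}\subset H$, and Harnack's inequality gives $w_j\gtrsim\eta$ on $\{n_y\le1/2\}$. By the maximum principle, $w_j\gtrsim\eta\,(n_y^{1-m}-1)$ on $\{1/2\le n_y<1\}$. Since $n_y(y*se_1)=1-s$, we get $w_j(y*se_1)\ge c\eta s$ for $0<s\le1/2$. These points cover $H\cap B(0,1/2)$, so
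\[
\alpha(r_j/2)\ge\alpha(Lr_j)+c\eta .
\]
This is absurd as $j\to\infty$. Thus $u_0=\alpha\xi_1$ in $H$.

\smallskip
It follows that $u_0=0$ on $\partial H$. Since $u_0\approx d(\cdot,E_0)$, we have $\partial H\subset E_0$, contrary to (a).
\end{proof}

\subsection{Proof of Proposition \ref{prop:ext}}

Suppose that no exterior corkscrew constant works for some fixed values of the allowable constants. For each $N$ we then find a domain, and a ball $B(x,r)$ centered on its boundary, containing no exterior ball of radius $c_Nr/N$. Apply Lemma \ref{lem:select}, and translate and dilate so that $y=0$ and $\rho=1$. We obtain domains $\Omega_N$ such that $B(0,N)$ contains no exterior ball of radius $1/N$. Along a subsequence, $\pO_N\to E$ and the same alternative of Lemma \ref{lem:select} holds for all $N$.

If $p\notin E$, then for large $N$ the ball $B(p,d(p,E)/2)$ misses $\pO_N$. It cannot be an exterior ball, so it lies in $\Omega_N$. By \eqref{eq:curve} and Ahlfors regularity, $E$ is therefore permeable. Under alternative (ii), $E$ lies in a vertical plane. Under alternative (i), a subsequence of the rescaled functions converges in $\HH^n\setminus E$ to a harmonic function $u\approx d(\cdot,E)$. Both conclusions contradict Lemma \ref{lem:limit}. \qed

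\section{Big pieces and the strong geometric lemma}\label{sec:big}

We use two known results.

\begin{theorem}[\cite{FOR}]\label{thm:FOR}
For $n\ge1$, the boundary of a chord-arc domain in $\HH^n$ has big pieces of intrinsic Lipschitz graphs.
\end{theorem}

\begin{theorem}[\cite{CLY1}]\label{thm:CLY}
For $n\ge2$, intrinsic $\kappa$-Lipschitz graphs in $\HH^n$ satisfy \eqref{eq:SGL} with $C=C(n,\kappa)$.
\end{theorem}

The next statement is an instance of the stability of geometric lemmas under big pieces, due to David and Semmes \cite{DS}. We include the short proof.

\begin{prop}\label{prop:BP}
If $n\ge2$ and $\pO$ has big pieces of intrinsic Lipschitz graphs, then $\pO$ satisfies the strong geometric lemma.
\end{prop}

\begin{proof}
Fix a cube $Q$ and a graph $\Gamma$ with $\sigma(Q\cap\Gamma)\gtrsim\sigma(Q)$. We claim that for $x\in Q\cap\Gamma$,
\begin{equation}\label{eq:compare}
\beta(x,r)^2\lesssim\beta_\Gamma(x,4r)^2+r^{-m}\int_{\Delta(x,r)}\Big(\frac{d(y,\Gamma)}r\Big)^2d\sigma(y).
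\end{equation}
Let $P$ be a minimizing plane for $\beta_\Gamma(x,4r)$. It meets $\overline{B(x,4r)}$. For $h\in2^{\mathbb Z}$ let
\[
S_h=\{y\in\Delta(x,r):h<d(y,P)\le2h,\ d(y,\Gamma)<h/8\},
\]
which is empty unless $h<5r$. Take a maximal $h/4$-separated subset of $S_h$. Near each of its points place a ball of radius $h/8$ centered on $\Gamma$, with center within distance $h/8$ of that point. These balls have bounded overlap and lie in $B(x,4r)$, and $3h/4\le d(\cdot,P)\le9h/4$ on them. By the Ahlfors regularity of both sets,
\[
\sigma(S_h)\lesssim\mathcal H^m\big(\Gamma\cap B(x,4r)\cap\{3h/4\le d(\cdot,P)\le9h/4\}\big).
\]
Multiply by $h^2$ and sum over $h$. Points outside $\bigcup_hS_h$ satisfy $d(y,P)\le16\,d(y,\Gamma)$, so \eqref{eq:compare} follows.

Now integrate \eqref{eq:compare} over $x\in Q\cap\Gamma$ and $r<C\ell(Q)$ against $d\sigma\,dr/r$. The first term contributes $O(\sigma(Q))$ by Theorem \ref{thm:CLY}. So does the second, by Fubini's theorem, because only $r>d(y,\Gamma)$ occurs. By Chebyshev's inequality, $\sum_{Q'\subset Q}\beta(Q')^21_{Q'}\lesssim1$ on half of $Q\cap\Gamma$. Lemma \ref{lem:JN} finishes the proof.
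\end{proof}

\section{Estimates on sawtooth regions in the first Heisenberg group}\label{sec:H1}

In this section $n=1$, and we write $X=X_1$, $Y=Y_1$.

\begin{prop}\label{prop:H1}
If $\Omega\subset\HH^1$ and $\omega\in A_\infty(\sigma)$, then $\pO$ satisfies the strong geometric lemma.
\end{prop}

\subsection{A divergence identity}

\begin{lemma}\label{lem:identity}
Let $\varphi\ge0$ be Lipschitz with compact support in $\Omega\subset\HH^1$. Let $u$ be positive and harmonic in $B(p,\delta(p)/2)$ for every $p\in\operatorname{supp}\varphi$. Then
\[
\int u\,|\nabla u|^2|\nabla^2u|^2\,\varphi\lesssim\int(u/\delta)^5\,|\nabla\varphi|.
\]
\end{lemma}

\begin{proof}
Put $W=X-iY$, so that $\overline WW=\LL-iT$ and $[W,\overline W]=2iT$. Set
\[
g=Wu,\qquad S=Wg,\qquad z=Tu,\qquad N=|g|^2=|\nabla u|^2 .
\]
The function $z$ is harmonic, and
\[
\overline Wg=-iz,\qquad\overline WS=-3iWz,\qquad WN=\bar gS+izg,\qquad2|\nabla^2u|^2=|S|^2+z^2.
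\]
For real $h$ we have $\bar g\,Wh=\nabla u\cdot\nabla h+i\,\nabla^\perp u\cdot\nabla h$. Define
\[
\mathcal A=uN|S|^2,\qquad\mathcal B=uNz^2,\qquad\mathcal C=uz\im(\bar g^2S).
\]
Write $F_1\equiv F_2$ if $F_1-F_2=\divg\Xi$ with $|\Xi|\lesssim(u/\delta)^5$. Every field used below obeys this bound, by the interior estimates $|\nabla^ku|\lesssim u/\delta^k$.

\smallskip\noindent\textbf{Step 1.} By \eqref{eq:bochner} and the formula for $WN$,
\begin{gather*}
\LL N=|S|^2+z^2+4\nabla^\perp u\cdot\nabla z,\\
u|\nabla N|^2=\mathcal A+\mathcal B+2\mathcal C,\qquad uz\,\nabla^\perp u\cdot\nabla N=\mathcal C+\mathcal B.
\end{gather*}
Expanding $\divg(uNz\nabla^\perp u)$ with \eqref{eq:perp} gives $uN\,\nabla^\perp u\cdot\nabla z\equiv-\mathcal C-2\mathcal B$. Also $u\LL(N^2)=\divg(u\nabla N^2-N^2\nabla u)\equiv0$. Hence
\[
0\equiv uN\LL N+u|\nabla N|^2\equiv(\mathcal A+\mathcal B-4\mathcal C-8\mathcal B)+(\mathcal A+\mathcal B+2\mathcal C),
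\]
that is,
\begin{equation}\label{eq:ABC}
\mathcal A-3\mathcal B\equiv\mathcal C.
\end{equation}

\smallskip\noindent\textbf{Step 2.} Expanding $\divg(u^2z^2\nabla u)$ and $\divg(u^3z\nabla z)$ gives
\begin{equation}\label{eq:z}
u^2z\,\nabla u\cdot\nabla z\equiv-\mathcal B,\qquad u^3|\nabla z|^2\equiv3\mathcal B.
\end{equation}
So $V=2zg+uWz$ satisfies $u|V|^2\equiv4\mathcal B-4\mathcal B+3\mathcal B=3\mathcal B$. Next,
\[
\overline W(u^2z\bar gS)=u\,\overline V\bar gS+u^2z|S|^2-3i\,u^2z\,\bar g\,Wz .
\]
The imaginary part of the left side is a divergence, and the middle term on the right is real. Therefore $u\im(\overline V\bar gS)\equiv-3\mathcal B$, by \eqref{eq:z}.

\smallskip\noindent\textbf{Step 3.} Let $R=\bar gS+iV$. By Step 2 and \eqref{eq:ABC},
\[
u|R|^2=\mathcal A+u|V|^2+2u\im(\overline V\bar gS)\equiv\mathcal A-3\mathcal B\equiv\mathcal C.
\]
On the other hand, by \eqref{eq:z},
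\[
\mathcal C=uz\im(\bar gR)-uz\re(\bar gV)=uz\im(\bar gR)-2\mathcal B-u^2z\,\nabla u\cdot\nabla z\equiv uz\im(\bar gR)-\mathcal B.
\]
Combining the last two displays, we arrive at
\[
u\big(|R|^2+Nz^2-z\im(\bar gR)\big)\equiv0 .
\]
The left side is at least $\mathcal B/2$ pointwise. Hence $\int\mathcal B\varphi\lesssim\int(u/\delta)^5|\nabla\varphi|$. The same bound for $\int\mathcal A\varphi$ follows from \eqref{eq:ABC}, because $|\mathcal C|\le(\mathcal A+\mathcal B)/2$. Finally, $\mathcal A+\mathcal B=2u|\nabla u|^2|\nabla^2u|^2$.
\end{proof}

\subsection{A Carleson estimate for the Green function}

Assume that $\omega\in A_\infty(\sigma)$. Fix a cube $Q_0$ with $\ell(Q_0)\le cR_0$ and a pole $p_0$ far from $Q_0$. Write $u=G(p_0,\cdot)$ and $\omega=\omega^{p_0}$. Every cube considered below has length at most $\ell(Q_0)$ and lies within distance $C\ell(Q_0)$ of $Q_0$.

Call $Q'$ \emph{adjacent} to $Q$ if $\ell(Q')\in\{\ell(Q),\ell(Q)/2\}$ and $Q'$ meets $\Delta(x_Q,2C_1\ell(Q))$. In each generation, some descendant $Q^*$ of $Q$ has $\omega(Q^*)/\sigma(Q^*)\le\omega(Q)/\sigma(Q)$. By \eqref{eq:CFMS} we may thus choose $Q^*$, a bounded number of generations below $Q$, with $u(A_{Q^*})\le u(A_Q)/2$.

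Let $\gamma_Q$ be the union of curves, given by uniformity, that join $A_Q$ to $A_{Q^*}$ and to each $A_{Q'}$ with $Q'$ adjacent to $Q$. Fix an allowable $\Lambda\ge2$ so large that
\[
U_Q=\{p\in\Omega:d(p,x_Q)\le\Lambda\ell(Q),\ \delta(p)\ge\ell(Q)/\Lambda\}
\]
contains the $4\ell(Q)/\Lambda$-neighborhood of $\gamma_Q$. The constant $K$ in the definition of a far pole is chosen after $\Lambda$. Define $a_Q\ge0$ by
\[
a_Q^2=\ell(Q)^{-m}\Big(\frac{\ell(Q)}{u(A_Q)}\Big)^5\int_{U_Q}u\,|\nabla u|^2|\nabla^2u|^2 .
\]
This number is unchanged if $u$ is multiplied by a positive constant.

\begin{lemma}\label{lem:carleson}
For each $Q$ we have $\sum_{Q'\subset Q}a_{Q'}^2\sigma(Q')\lesssim\sigma(Q)$.
\end{lemma}

\begin{proof}
Fix $Q$ and normalize $u(A_Q)=\ell(Q)$. Let $\mathcal T$ consist of the cubes $Q'\subset Q$ such that
\[
L^{-1}\frac{\omega(Q)}{\sigma(Q)}\le\frac{\omega(Q'')}{\sigma(Q'')}\le L\,\frac{\omega(Q)}{\sigma(Q)}\qquad\text{whenever }Q'\subset Q''\subset Q.
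\]
The maximal cubes violating the upper bound have total $\sigma$-measure at most $\sigma(Q)/L$. Those violating the lower bound have total $\omega$-measure at most $\omega(Q)/L$. So by $A_\infty$, for a large allowable $L$, half of $Q$ consists of points all of whose dyadic ancestors in $Q$ belong to $\mathcal T$. By Chebyshev's inequality and Lemma \ref{lem:JN}, it suffices to prove
\begin{equation}\label{eq:tree}
\sum_{Q'\in\mathcal T}a_{Q'}^2\sigma(Q')\lesssim\sigma(Q).
\end{equation}

Let $\mathcal T_k=\{Q'\in\mathcal T:\ell(Q')\ge2^{-k}\ell(Q)\}$ and
\[
\rho(p)=\min_{Q'\in\mathcal T_k}\big(d(p,x_{Q'})+\ell(Q')\big).
\]
This function is $1$-Lipschitz. Take a Lipschitz function $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $p\in\Omega$ put
\[
\varphi(p)=\psi\Big(\frac{\rho(p)}{2\Lambda^2\delta(p)}\Big)\,\psi\Big(\frac{d(p,x_Q)}{(\Lambda+C_1)\ell(Q)}\Big).
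\]
Then $\varphi$ has compact support in $\Omega$, and it equals $1$ on $U_{Q'}$ for each $Q'\in\mathcal T_k$. If $p\in\operatorname{supp}\varphi$, some $Q'\in\mathcal T_k$ has $\ell(Q')+d(p,x_{Q'})\lesssim\delta(p)\lesssim\ell(Q)$. An ancestor of $Q'$ in $\mathcal T$ then has length comparable to $\delta(p)$. So $u\approx\delta$ on $\operatorname{supp}\varphi$, by \eqref{eq:CFMS} and Harnack's inequality. The sets $U_{Q'}$ have bounded overlap, and Lemma \ref{lem:identity} yields
\[
\sum_{Q'\in\mathcal T_k}a_{Q'}^2\sigma(Q')\lesssim\int|\nabla\varphi| .
\]

The derivative of the second factor of $\varphi$ contributes $O(\ell(Q)^m)$ to this integral. The derivative of the first contributes at most $C\int_Z\delta^{-1}$, where $Z$ is the part of $\operatorname{supp}\varphi$ on which $2\Lambda^2\delta\le\rho\le4\Lambda^2\delta$. If $p\in Z$, the points $y\in\pO$ with $d(y,p)\le2\delta(p)$ form a set of measure $\gtrsim\delta(p)^m$, and they satisfy $\rho(y)\approx\delta(p)$. By Fubini's theorem,
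\[
\int_Z\delta^{-1}\lesssim\int_{\Delta(x_Q,C\ell(Q))}\rho(y)^{-m-1}\,|B(y,C\rho(y))|\,d\sigma(y)\lesssim\sigma(Q).
\]
Letting $k\to\infty$ gives \eqref{eq:tree}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:H1}}

We first show that there is $\eta>0$ such that $a_Q\le\eta$ implies
\begin{equation}\label{eq:affine}
|\nabla u|\approx\frac{u(A_Q)}{\ell(Q)},\qquad|\nabla^2u|\lesssim a_Q\,\frac{u(A_Q)}{\ell(Q)^2}\qquad\text{on }\gamma_Q.
\end{equation}
Normalize $\ell(Q)=u(A_Q)=1$. Cover $\gamma_Q$ by a chain of boundedly many balls $B_k$ of radius $1/\Lambda$ centered on it, and let $O=\bigcup_k2B_k$. On $O$ we have $u\approx1$, the function $N=|\nabla u|^2$ is uniformly Lipschitz, and $\|\nabla N\|_{L^2(O)}\lesssim a_Q$. By the Poincar\'e inequality, the oscillation of $N$ on $O$ therefore tends to $0$ with $a_Q$. Since $u(A_{Q^*})\le1/2$, we have $N\gtrsim1$ at some point of $\gamma_Q$. So $N\approx1$ on $O$ if $\eta$ is small, and then $\|\nabla^2u\|_{L^2(O)}\lesssim a_Q$.

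Two more applications of the Poincar\'e inequality give affine functions $\lambda_k$ with $\|u-\lambda_k\|_{L^2(2B_k)}\lesssim a_Q$. The interior estimates for the harmonic functions $u-\lambda_k$ complete the proof of \eqref{eq:affine}.

For $q\in\Omega$ let $L_q(p)=u(q)+\nabla u(q)\cdot(\xi(p)-\xi(q))$. If $a_Q\le\eta$, put $\lambda_Q=L_{A_Q}/|\nabla u(A_Q)|$. Otherwise let $\lambda_Q$ be any unit affine function vanishing at $x_Q$. In both cases $|\lambda_Q|\lesssim\ell(Q)$ on $B(x_Q,2C_1\ell(Q))$. We claim that for $Q'$ adjacent to $Q$,
\begin{equation}\label{eq:adjacent}
|\lambda_Q-\lambda_{Q'}|\lesssim(a_Q+a_{Q'})\,\ell(Q)\qquad\text{on }B(x_Q,2C_1\ell(Q)).
\end{equation}
This is trivial if $a_Q>\eta$ or $a_{Q'}>\eta$. Otherwise, note that along a horizontal curve $q(s)$,
\[
\frac d{ds}L_{q(s)}(p)=\Big(\frac d{ds}\nabla u(q(s))\Big)\cdot\big(\xi(p)-\xi(q(s))\big).
\]
Integrating from $A_Q$ to $A_{Q'}$ and using \eqref{eq:affine} gives \eqref{eq:adjacent}.

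Let $x\in\Delta(x_Q,2C_1\ell(Q))$. As the cubes $Q'\ni x$ shrink, $\lambda_{Q'}(x)\to0$. So \eqref{eq:adjacent} telescopes to
\[
|\lambda_Q(x)|\lesssim a_Q\ell(Q)+\sum_{Q'\ni x,\ \ell(Q')\le\ell(Q)}a_{Q'}\ell(Q').
\]
By the Cauchy--Schwarz inequality,
\[
\beta(Q)^2\sigma(Q)\lesssim\sum_{\ell(Q')\le\ell(Q),\ d(Q',Q)\le C\ell(Q)}\frac{\ell(Q')}{\ell(Q)}\,a_{Q'}^2\sigma(Q').
\]
Sum over $Q\subset Q_0$, exchange the sums, and apply Lemma \ref{lem:carleson} to the boundedly many cubes of length $\ell(Q_0)$ near $Q_0$. We obtain $\sum_{Q\subset Q_0}\beta(Q)^2\sigma(Q)\lesssim\sigma(Q_0)$. \qed

\part{From geometry to harmonic measure}\label{part:II}

In this part $n\ge1$ is arbitrary. Section \ref{sec:D} derives the Carleson measure estimate from the strong geometric lemma, and Section \ref{sec:Ainfty} derives $A_\infty$ from that estimate. Section \ref{sec:end} assembles the proofs and shows that the restriction $n\ge2$ is necessary.

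\section{Construction of a regularized distance}\label{sec:D}

Throughout this section $\pO$ satisfies the strong geometric lemma. By Proposition \ref{prop:ext}, $\Omega$ has exterior corkscrews.

\begin{lemma}\label{lem:planes}
Let $\lambda,\lambda'$ be unit affine functions with $\int_{\Delta(x,r)}(\lambda^2+\lambda'^2)\,d\sigma\le b^2r^{m+2}$, where $r<R_0$. After possibly replacing $\lambda'$ by $-\lambda'$, we have $|\nabla(\lambda-\lambda')|\lesssim b$, and $|\lambda-\lambda'|\lesssim br$ on $B(x,r)$.
\end{lemma}

\begin{proof}
Choose the sign so that the gradients satisfy $a\cdot a'\ge0$. On a set $S\subset\Delta(x,r)$ with $\sigma(S)\gtrsim r^m$ we have $|\lambda|+|\lambda'|\lesssim br$. So it suffices to show that $\theta=|a-a'|\lesssim b$.

Suppose that $\theta>0$. The functions $(\lambda-\lambda')/\theta$ and $(\lambda+\lambda')/|a+a'|$ have orthonormal gradients. On $S$ both are bounded by $\eta r$, where $\eta=Cb/\theta$. If $\eta<1$, the $\eta r$-neighborhood of $S$ therefore has volume $\lesssim\eta^2r^{m+1}$. Thus $S$ is covered by $C\eta^{1-m}$ balls of radius $\eta r$, and $\sigma(S)\lesssim\eta r^m$. In all cases $\eta\gtrsim1$.
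\end{proof}

\begin{lemma}\label{lem:D}
There are a smooth function $D\approx\delta$ and a function $0\le b\le1$ on $\Omega$ such that
\begin{gather}
\big||\nabla D|^2-1\big|+\delta\,|\nabla^2D|\lesssim b,\label{eq:D}\\
\int_{B(x,r)\cap\Omega}\frac{b^2}\delta\lesssim r^m\qquad(x\in\pO,\ r>0).\label{eq:b}
\end{gather}
\end{lemma}

\begin{proof}
Take a Whitney covering of $\Omega$ by balls $B_i=B(p_i,\delta_i/10)$, $\delta_i=\delta(p_i)$, with bounded overlap. Take a smooth partition of unity $\varphi_i$, supported in $B_i$, with $|\nabla^k\varphi_i|\lesssim\delta_i^{-k}$. Let $x_i\in\pO$ be nearest to $p_i$. Fix a dimensional constant $L$ such that the box
\[
I_i=x_i*\{|\xi|<5\delta_i,\ |t|<(5\delta_i)^2\}
\]
lies in $B(x_i,L\delta_i/2)$. This box is convex in $\RR^{2n+1}$ and contains $B(x_i,5\delta_i)$.

Let $\varepsilon>0$ be small. Call $i$ \emph{good} if $L\delta_i<R_0$ and $\beta(x_i,L\delta_i)\le\varepsilon$, and \emph{bad} otherwise. For bad $i$, let $b_i=1$ and let $\lambda_i$ be the constant $\delta_i$. For good $i$, let $b_i=\beta(x_i,L\delta_i)$, and let $\lambda_i$ be a unit affine function that defines a minimizing plane, with $\lambda_i(p_i)\ge0$.

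Let $i$ be good. By \eqref{eq:sup}, $|\lambda_i|\le\varepsilon'\delta_i$ on $\pO\cap I_i$, where $\varepsilon'\to0$ as $\varepsilon\to0$. The two convex sets $I_i\cap\{\pm\lambda_i>\varepsilon'\delta_i\}$ thus miss $\pO$. For small $\varepsilon$, the two corkscrew conditions in $B(x_i,\delta_i)$ force one of them into $\Omega$ and the other into the exterior. So the horizontal line normal to the plane through any point of $B_i$ meets $\pO$ within distance $2\varepsilon'\delta_i$ of the plane. Together with the bound on $\pO\cap I_i$ and our choice of sign, this gives
\begin{equation}\label{eq:close}
|\lambda_i-\delta|\le2\varepsilon'\delta_i\qquad\text{on }B_i.
\end{equation}

If $i,j$ are good and $B_i\cap B_j\ne\emptyset$, apply Lemma \ref{lem:planes} on $\Delta(x_j,\delta_j)$. By \eqref{eq:close} no change of sign occurs when $\varepsilon$ is small. Hence
\begin{equation}\label{eq:ij}
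|\lambda_i-\lambda_j|+\delta_j|\nabla(\lambda_i-\lambda_j)|\lesssim(b_i+b_j)\,\delta_j\qquad\text{on }B_j.
\end{equation}

Set $D=\sum_i\varphi_i\lambda_i$ and $b(p)=\max\{b_i:p\in B_i\}$. Then $D\approx\delta$ and $|\nabla D|+\delta|\nabla^2D|\lesssim1$. This gives \eqref{eq:D} at points of bad balls. At any other point $p\in B_j$, differentiate $D-\lambda_j=\sum_i\varphi_i(\lambda_i-\lambda_j)$, and use \eqref{eq:ij}, $|\nabla\lambda_j|=1$ and $\nabla^2\lambda_j=0$.

Finally, if $L\delta_i<R_0$, then
\[
\int_{B_i}\frac{b_i^2}\delta\lesssim\varepsilon^{-2}\int_{2L\delta_i}^{4L\delta_i}\int_{\Delta(x_i,\delta_i)}\beta(y,s)^2\,d\sigma(y)\,\frac{ds}s .
\]
These regions of integration have bounded overlap. There are only boundedly many other indices, and they matter only when $r\gtrsim R_0$. So \eqref{eq:b} follows from \eqref{eq:SGL}.
\end{proof}

\begin{prop}\label{prop:CME}
If $\pO$ satisfies the strong geometric lemma, then \eqref{eq:CME} holds.
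\end{prop}

\begin{proof}
Put $e=|\nabla D|^2-1$ and
\[
\Theta=D\,(\LL D)\,\nabla D-\tfrac12(D\nabla e-e\nabla D)+2D\,(TD)\,\nabla^\perp D.
\]
By \eqref{eq:bochner} and \eqref{eq:perp}, the divergences of these three terms are
\begin{gather*}
(1+e)\LL D+D(\LL D)^2+D\,\nabla D\cdot\nabla\LL D,\\
\tfrac12e\,\LL D-D|\nabla^2D|^2-D\,\nabla D\cdot\nabla\LL D-2D\,\nabla^\perp D\cdot\nabla TD,\\
2D\,\nabla^\perp D\cdot\nabla TD+2nD\,(TD)^2 .
\end{gather*}
All derivatives of order three cancel in the sum, and we obtain
\begin{equation}\label{eq:LD}
\divg(\nabla D-\Theta)=F:=D|\nabla^2D|^2-D(\LL D)^2-2nD(TD)^2-\tfrac32e\,\LL D .
\end{equation}
By \eqref{eq:D} we have $|\Theta|\lesssim b$ and $|F|\lesssim b^2/\delta$.

Let $u$ be harmonic with $|u|\le1$, so that $\delta|\nabla u|\lesssim1$. For $0<s<r$ take a Lipschitz function $0\le\varphi\le1$, supported in $\Omega\cap B(x,2r)\cap\{\delta\ge s\}$, equal to $1$ on $\Omega\cap B(x,r)\cap\{\delta\ge2s\}$, and with $|\nabla\varphi|\lesssim r^{-1}+s^{-1}1_{\{\delta\le2s\}}$. By Ahlfors regularity, $\int|\nabla\varphi|\lesssim r^m$. Test $\LL u=0$ against $uD\varphi^2$, write $\nabla D=(\nabla D-\Theta)+\Theta$, and use \eqref{eq:LD}. This gives
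\begin{align*}
I:=\int|\nabla u|^2D\varphi^2
&=\frac12\int u^2F\varphi^2+\int u^2\varphi\,(\nabla D-\Theta)\cdot\nabla\varphi\\
&\qquad-\int u\,\varphi^2\,\nabla u\cdot\Theta-2\int uD\varphi\,\nabla u\cdot\nabla\varphi .
\end{align*}
By \eqref{eq:b} and the Cauchy--Schwarz inequality, $I\lesssim r^m+r^{m/2}I^{1/2}$. Since $I$ is finite, $I\lesssim r^m$. Now let $s\to0$.
\end{proof}

\section{From Carleson measure estimates to the $A_\infty$ property}\label{sec:Ainfty}

\begin{prop}\label{prop:Ainfty}
If \eqref{eq:CME} holds, then $\omega\in A_\infty(\sigma)$.
\end{prop}

\begin{proof}
We verify \eqref{eq:crit}. Fix a cube $Q_0$ and a pole far from it. Let $\omega$ be the harmonic measure with this pole, and let $\tau$ be twice its dyadic doubling constant in $Q_0$. Suppose that $E\subset Q_0$ and $\omega(E)<\tau^{-k}\omega(Q_0)$. Choose an open set $O\supset E$ satisfying the same bound.

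For $1\le j\le k$ let $\mathcal S_j$ be the family of maximal cubes $Q\subset Q_0$ with $\omega(O\cap Q)>\tau^{-j}\omega(Q)$. Each $\mathcal S_j$ covers $E$. By maximality, its cubes satisfy $\omega(O\cap Q)\le\frac12\tau^{1-j}\omega(Q)$. For $j\ge2$ and $Q\in\mathcal S_j$, let $E_Q$ be $Q$ minus the union of the cubes of $\mathcal S_{j-1}$. The sets $E_Q$ are pairwise disjoint, and
\[
\omega(Q\setminus E_Q)\le\tau^{j-1}\omega(O\cap Q)\le\omega(Q)/2 .
\]

Put $u_Q(q)=\omega^q(E_Q)$. The change of pole formula gives $u_Q(A_Q)\ge c$. Lemma \ref{lem:JK} and the upper bound for $G$ give
\[
u_Q\big(A(x_Q,L\ell(Q))\big)\lesssim L^{1-m},
\]
so this value is below $c/2$ for a large allowable $L$. Join the two points by a curve satisfying \eqref{eq:curve}. At some point of the curve $|\nabla u_Q|\gtrsim1/\ell(Q)$. By the interior bound for $\nabla^2u_Q$, this persists on a ball of radius comparable to $\ell(Q)$. Hence, with $B^*=B(x_{Q_0},C\ell(Q_0))$,
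\[
\sigma(Q)\lesssim\int_{B^*\cap\Omega}|\nabla u_Q|^2\,\delta .
\]

Since the $E_Q$ are disjoint, every finite sum $\sum\pm u_Q$ is bounded by $1$. Apply \eqref{eq:CME} to such sums, average over the signs, and exhaust the families. We obtain
\[
(k-1)\,\sigma(E)\le\sum_{j=2}^k\sum_{Q\in\mathcal S_j}\sigma(Q)\lesssim\sum_{j=2}^k\sum_{Q\in\mathcal S_j}\int_{B^*\cap\Omega}|\nabla u_Q|^2\,\delta\lesssim\sigma(Q_0).
\]
Taking $k$ large proves \eqref{eq:crit}.
\end{proof}

\section{Proof of the main results and optimality}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For every $n$, Propositions \ref{prop:CME} and \ref{prop:Ainfty} give $(2)\Rightarrow(3)\Rightarrow(1)$. Proposition \ref{prop:ext} and Theorem \ref{thm:FOR} give $(1)\Rightarrow(4)\Rightarrow(5)$. If $n\ge2$, Proposition \ref{prop:BP} gives $(5)\Rightarrow(2)$. If $n=1$, Proposition \ref{prop:H1} gives $(1)\Rightarrow(2)$.
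\end{proof}

\begin{lemma}\label{lem:graph}
The region $\Omega$ above an intrinsic $\kappa$-Lipschitz graph $\Gamma\subset\HH^n$ is chord-arc, with constants depending only on $n$ and $\kappa$.
\end{lemma}

\begin{proof}
Every point is uniquely of the form $p*se_1$ with $p\in\Gamma$ and $s\in\RR$. Let $\rho$ be the distance between $p*se_1$ and $p'*s'e_1$, where $s>0\ge s'$. By \eqref{eq:cone},
\[
|s|+|s'|-\rho\le|\xi_1(p)-\xi_1(p')|\le\kappa\,(|s|+|s'|+\rho).
\]
So $B(p*se_1,cs)\subset\Omega$ with $c=(1-\kappa)/(1+\kappa)$, and the same holds below the graph. This shows that $\pO=\Gamma$ and gives both corkscrew conditions.

Let $q,q'\in\Omega$ and $r=d(q,q')$. By the group law, $d(q*Lre_1,q'*Lre_1)\lesssim\sqrt L\,r$ for $L\ge1$. Both of these points are at distance at least $cLr$ from $\Gamma$. For large $L$, the segments from $q$ and $q'$ to these points, together with a geodesic between them, form a curve as in the definition of uniformity.
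\end{proof}

The counterexample uses the following theorem of Chousionis, Li and Young.

\begin{theorem}[\cite{CLY2}]\label{thm:CLY2}
There are $\kappa<1$ and intrinsic $\kappa$-Lipschitz graphs $\Gamma_k\subset\HH^1$, containing $0$, such that
\[
\int_0^1\int_{\Gamma_k\cap B(0,1)}\beta_{\Gamma_k}(y,r)^2\,d\mathcal H^3(y)\,\frac{dr}r\longrightarrow\infty\qquad\text{as }k\to\infty.
\]
\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $n\ge2$, combine Lemma \ref{lem:graph}, Theorem \ref{thm:CLY} and Theorem \ref{thm:main}.

For $n=1$, rotate the graphs of Theorem \ref{thm:CLY2} so that they satisfy \eqref{eq:cone}. Put $q_k=2^{-k}e_2$, $r_k=\kappa2^{-k}/16$ and
\[
\Gamma_k'=q_k*\dil_{r_k}\big(\Gamma_k\cap B(0,2)\big).
\]
If $p\in\Gamma'_k$ and $q\in\Gamma'_j$ with $j>k$, then
\[
|\xi_1(p)-\xi_1(q)|\le4r_k=\kappa\,2^{-k-2},\qquad d(p,q)\ge2^{-k-1}-4r_k\ge2^{-k-2}.
\]
So $\bigcup_k\Gamma'_k$ satisfies \eqref{eq:cone}, and it is contained in an intrinsic Lipschitz graph $\Gamma$.

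Enlarging a set can only increase its $\beta$-numbers. Hence the left side of \eqref{eq:SGL} for $\Gamma$ and the ball $B(q_k,r_k)$, divided by $r_k^3$, tends to infinity. By Lemma \ref{lem:graph} and Proposition \ref{prop:H1}, the harmonic measure of the region above $\Gamma$ is not in $A_\infty(\sigma)$.
\end{proof}

\begin{remark}
The last domain satisfies (4) and (5) of Theorem \ref{thm:main}, but not (1). So the restriction $n\ge2$ in the final assertion of that theorem cannot be removed.
\end{remark}

\end{document}
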